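\documentclass[11pt,a4paper]{article}
\usepackage[left=2cm,top=2.5cm,bottom=2.5cm,right=2cm]{geometry}
\usepackage{mathtools,amssymb,amsthm,enumitem}
\usepackage[british]{babel}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\per}{per}

\begin{document}

\title{\bfseries Filling geodesics on hyperbolic surfaces of large genus:\\ sharp threshold and exact limit law}
\author{Claude}
\date{Autonomous unpublished manuscript}
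\maketitle

\begin{abstract}
\noindent
We determine the length at which typical closed geodesics begin to cut a hyperbolic surface of large genus $g$ into discs. On a Weil--Petersson random surface the threshold is $2\pi^2g$. A uniformly chosen closed geodesic of length at most $2\pi^2sg$ is filling with limiting probability $0$ if $s\le1$ and $\sqrt{1-s^{-2}}$ if $s>1$. Previously, typical geodesics were known to be filling only at lengths beyond $g(\log g)^2$. The constant $2\pi^2$ corresponds to the critical intensity of the hyperbolic Poisson zero cell, and we obtain the same threshold for arithmetic congruence surfaces. For arbitrary surfaces with spectral gap and systole bounded from below, we show that length of order $g\log g$ suffices and that this order is optimal. The proofs combine Crofton's formula with a second-moment estimate based on spherical functions.
\end{abstract}

\section{Introduction and main results}

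A closed geodesic on a closed hyperbolic surface $X$ is called \emph{filling} if all components of its complement are discs. We study the proportion
\[
\Fill(X,L)\coloneqq\frac{\#\{\text{filling closed geodesics on $X$ of length at most $L$}\}}{\#\{\text{closed geodesics on $X$ of length at most $L$}\}},
\]
where closed geodesics are primitive unless stated otherwise. For fixed $X$ this proportion tends to $1$ as $L\to\infty$, since long closed geodesics equidistribute. Our question is how large $L$ has to be in terms of the genus $g$.

We call $(X_g)$ an \emph{expander sequence} if the genus $g$ of $X_g$ tends to infinity, possibly along a subsequence of the integers, and there is $\delta>0$ such that
\[
\lambda_1(X_g)\ge\delta\qquad\text{and}\qquad\sys(X_g)\ge\delta .
\]
Here $\lambda_1$ is the first positive eigenvalue of the Laplacian and $\sys$ is the length of a shortest closed geodesic. Dozier and Sapir \cite{DS} proved that $\Fill(X_g,L_g)\to1$ along every expander sequence if $L_g/(g(\log g)^2)\to\infty$. They deduced the same for several models of random surfaces, including the Weil--Petersson model. To our knowledge this is the best result so far, see also the recent discussion in \cite{BP}. In the other direction, the isoperimetric inequality shows that every filling geodesic has length at least $2\pi(g-1)$. Thus even the order of magnitude of the transition was unknown.

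Our approach comes from hyperbolic stochastic geometry. A surface of genus $g$ has area $V=4\pi(g-1)$. Near a typical point, a random geodesic of length $L$ should resemble a Poisson line process in the hyperbolic plane $\HH^2$ with intensity $L/V$. The zero cell of that process is unbounded with positive probability precisely if the intensity is below $\pi/2$, see \cite{BJST,PB}. This suggests the scaling
\begin{equation}\label{eq:scaling}
\frac{L_g}{2\pi^2g}\longrightarrow s\in(0,\infty],\qquad\text{or equivalently}\qquad\frac{L_g}{V}\longrightarrow\frac{\pi s}{2}.
\end{equation}
B\"uhler and Th\"ale \cite{BT} analysed the zero cell at and above the critical intensity in two steps. Crofton's formula turns avoidance probabilities into exponentials of lengths, and the resulting second moment is diagonalised by spherical functions. We carry this scheme over to a compact surface, where the spectral gap supplies the required decay. It shows that a random closed geodesic avoids an arc of length $t$ with probability about $e^{-st}$, as long as the arc does not return close to itself. This has to be weighed against the growth rate $e^t$ of the number of arcs.

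Our first main result confirms the prediction for random surfaces and gives the full profile of the transition. We use the conventions $e^{-\infty}=\infty^{-1}=0$.

\begin{theorem}[Sharp threshold on random surfaces]\label{thm:wp}
Let $X_g$ be distributed according to the Weil--Petersson probability measure on the moduli space of closed hyperbolic surfaces of genus $g$, and assume \eqref{eq:scaling}. Then
\[
\lim_{g\to\infty}\EE\Fill(X_g,L_g)=
\begin{cases}
0,& s\le1,\\[2pt]
\sqrt{1-s^{-2}},& s>1.
\end{cases}
\]
Moreover, $\Fill(X_g,L_g)$ converges in distribution to $\prod_{t\in\mathcal P}(1-e^{-st})$, where $\mathcal P$ is a Poisson process on $(0,\infty)$ with intensity measure $t^{-1}(\cosh t-1)\,dt$.
\end{theorem}

In particular, $\Fill(X_g,L_g)\to1$ in probability if and only if $L_g/g\to\infty$. For $1<s<\infty$ the proportion of filling geodesics remains random in the limit, and all of its moments are explicit.

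\begin{corollary}[Exact moments]\label{cor:moments}
In the setting of Theorem \ref{thm:wp}, for $s>1$ and every integer $k\ge1$,
\[
\lim_{g\to\infty}\EE\Fill(X_g,L_g)^k=\prod_{j=1}^k\Bigl(1-\frac1{j^2s^2}\Bigr)^{\frac{(-1)^{j+1}}2\binom kj}.
\]
\end{corollary}

The threshold is not particular to the Weil--Petersson model. The next two results are deterministic and describe its two sides. We write $\ell(\beta)$ for the length of $\beta$ and $\mathcal S(X)$ for the set of unoriented simple closed geodesics on $X$.

\begin{theorem}[Subcritical regime]\label{thm:sub}
Let $(X_g)$ be an expander sequence such that, for every $r>0$, the set of points with injectivity radius less than $r$ has area $o(g)$. If \eqref{eq:scaling} holds with $s<1$, then $\Fill(X_g,L_g)\to0$.
\end{theorem}

\begin{theorem}[Supercritical product formula]\label{thm:super}
Let $s_0>1$ and let $(X_g)$ be an expander sequence with the following properties.
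\begin{enumerate}[label=\textup{(H\arabic*)}]
\item\label{H1} For all $D,r>0$ and all sufficiently large $g$, any two distinct lines in $\HH^2$ which cover closed geodesics of $X_g$ of length at most $D$ have distance at least $r$.
\item\label{H2} $\sup_g\sum_{\beta\in\mathcal S(X_g)}e^{-s_0\ell(\beta)}<\infty$.
\end{enumerate}
If \eqref{eq:scaling} holds with $s>s_0$, then
\[
\Fill(X_g,L_g)=\prod_{\beta\in\mathcal S(X_g)}\bigl(1-e^{-s\ell(\beta)}\bigr)+o(1).
\]
\end{theorem}

As an example, consider the arithmetic surfaces of Buser and Sarnak \cite{BS}. Fix positive integers $A,B$ such that the form $x_0^2-Ax_1^2-Bx_2^2+ABx_3^2$ has no non-trivial rational zero. The integer vectors on which it equals $1$, regarded as quaternions, form a cocompact lattice in $SL_2(\RR)$. For an odd prime $p$, let $\Gamma(p)$ be the subgroup of elements congruent to $(1,0,0,0)$ modulo $p$.

\begin{corollary}[Congruence surfaces]\label{cor:arith}
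Let $p\to\infty$ and assume \eqref{eq:scaling}, where $g$ is the genus of $\Gamma(p)\backslash\HH^2$. Then $\Fill(\Gamma(p)\backslash\HH^2,L_g)$ tends to $0$ if $s<1$ and to $1$ if $s>1$.
\end{corollary}

Finally, we return to the generality of \cite{DS}. Here a large number of short geodesics can delay filling, but only by one logarithmic factor.

\begin{theorem}[Arbitrary expanders]\label{thm:exp}
For every $\delta>0$ there is $C_\delta<\infty$ such that $\Fill(X_g,L_g)\to1$ along every expander sequence with constant $\delta$, provided that
\[
L_g\ge C_\delta\,\frac{g\log g}{\sys(X_g)}.
\]
On the other hand, there is an expander sequence with $\Fill(X_g,g\log g)\to0$.
\end{theorem}

Besides \cite{BT}, several earlier ideas enter our proofs. Counting closed geodesics by means of mixing goes back to Margulis \cite{Margulis} and was adapted to large genus in \cite{DS}. Assembling closed orbits from prescribed pieces is Bowen's specification \cite{Bowen}. The proof of Theorem \ref{thm:sub} uses a version of the trifurcation count of Burton and Keane \cite{BK}. We also mention two related results. On a fixed surface, a very long geodesic looks at microscopic scale like a Euclidean Poisson line process \cite{ALSW}. On a random regular graph, the set not visited by a random walk has a phase transition at linear time \cite{CTW}.

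\smallskip

The remaining sections are arranged as follows. Section \ref{sec:prelim} collects background material and contains the second-moment estimate. In Section \ref{sec:coupling} we replace a random closed geodesic by independent segments. Theorems \ref{thm:sub} and \ref{thm:super} are proved in Sections \ref{sec:sub} and \ref{sec:super}. Section \ref{sec:models} treats random and arithmetic surfaces, and Section \ref{sec:exp} contains the proof of Theorem \ref{thm:exp}.

\section{Preliminaries}\label{sec:prelim}

We usually drop the index $g$. Constants $C,c,\kappa>0$ may change from line to line. They never depend on $g$, but may depend on $\delta$ and on parameters which have been fixed before.

\subsection{Hyperbolic surfaces}

We use the upper half-plane model of $\HH^2$ with distance $d$, and write $X=\Gamma\backslash\HH^2$ with $\Gamma$ a torsion-free cocompact lattice in $G=PSL_2(\RR)$. The unit tangent bundle is $M=\Gamma\backslash G$, and the geodesic flow is $v\mapsto va_t$ with $a_t=\operatorname{diag}(e^{t/2},e^{-t/2})$. The Haar measure of $G$ is normalised so that $M$ has mass $V$, and $m$ denotes the invariant probability measure on $M$.

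Two geodesics \emph{cross} if they meet transversally. A closed geodesic is filling if and only if it crosses every member of $\mathcal S(X)$. If $h\in G$ is hyperbolic with translation length $\ell(h)$ and $z$ has distance $\rho$ from its axis, then
\begin{equation}\label{eq:displacement}
\sinh\frac{d(z,hz)}2=\cosh\rho\,\sinh\frac{\ell(h)}2.
\end{equation}
We also need the bounds
\begin{equation}\label{eq:crude}
\sys(X)\le2\log(4g-2),\qquad\#\{\text{closed geodesics of length at most }t\}\le CVe^t,
\end{equation}
see \cite[Chapters 4--6]{Buser}.

Let $\Sigma\subset X$ be the image of a segment or a ball in $\HH^2$, or a finite union of closed geodesics. Its \emph{lifts} are the $\Gamma$-translates of the segment or ball, respectively the lines covering the closed geodesics. We call $\Sigma$ \emph{$r$-isolated} if distinct lifts have distance at least $r$. An \emph{arc} is a segment in $\HH^2$ considered modulo $\Gamma$.

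\begin{lemma}\label{lem:stable}
For $\theta\in(0,\pi/2)$ and $t_0>0$ there is $\eta>0$ with the following property. If two segments of length at least $t_0$ meet at an angle in $[\theta,\pi-\theta]$ and lie in the $\eta$-neighbourhoods of lines $l_1$ and $l_2$, respectively, then $l_1$ and $l_2$ cross.
\end{lemma}

\begin{proof}
Move the intersection point to $i$, and keep from each segment a piece of length $t_0/2$ issuing from $i$. These configurations form a compact set. As $\eta\to0$, the lines $l_1,l_2$ converge uniformly to the lines spanned by the two pieces. Since crossing is an open condition, the claim follows.
\end{proof}

We always take $\eta\le\min\{\delta/16,1/2\}$. Let $Y\subset\HH^2$ be the preimage of a maximal $\eta$-separated subset of $X$. Then $Y$ is $\eta$-separated, and every point of $\HH^2$ is within distance $\eta$ of $Y$. An arc with both endpoints in $Y$ is called a \emph{test arc}. Comparing areas gives
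\begin{equation}\label{eq:net}
\#(\Gamma\backslash Y)\le CV,\qquad\#\{y\in Y:d(z,y)\le t\}\le Ce^t\quad\text{for all }z\in\HH^2,\ t\ge0.
\end{equation}

\subsection{Harmonic analysis on hyperbolic surfaces}

Let $e_0,e_1,\ldots$ be a real orthonormal basis of $L^2(X)$ consisting of Laplace eigenfunctions, with eigenvalues $\lambda_j=\frac14+\nu_j^2$ in increasing order. Averaging over circles of radius $t$ multiplies $e_j$ by the spherical function $\phi_{\nu_j}(t)$, see \cite{Helgason}. One has $\phi_{\nu_0}=1$ and
\[
|\phi_\nu(t)|\le e^{|\operatorname{Im}\nu|t}\phi_0(t)\le C(1+t)e^{-(\frac12-|\operatorname{Im}\nu|)t}.
\]
If $\lambda_1\ge\delta$, it follows that $|\phi_{\nu_j}(t)|\le Ce^{-\kappa t}$ for all $j\ge1$. Let $U\subset X$ be a Borel set with area $|U|$, and regard $\one_U$ also as a function on $M$. For $t\ge0$, Parseval's identity gives
\begin{equation}\label{eq:spherical}
\int_M\one_U(v)\one_U(va_t)\,m(dv)=\frac1V\sum_{j\ge0}\phi_{\nu_j}(t)\langle\one_U,e_j\rangle^2\le\frac{|U|^2}{V^2}+Ce^{-\kappa t}\frac{|U|}V.
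\end{equation}

For functions which also depend on the direction we use Ratner's mixing theorem \cite{Ratner}; see \cite{CHH,Matheus} for the uniformity of the constants. Let $\partial$ be the derivative along the circle fibres of $M$, and put $\|f\|_*=\|f\|_{L^2(m)}+\|\partial^3f\|_{L^2(m)}$. If $\lambda_1\ge\delta$, then for all smooth $f_1,f_2\colon M\to\RR$ and $t\ge0$,
\begin{equation}\label{eq:mixing}
\Bigl|\int_Mf_1(v)f_2(va_t)\,m(dv)-\int_Mf_1\,dm\int_Mf_2\,dm\Bigr|\le Ce^{-\kappa t}\|f_1\|_*\|f_2\|_*,
\end{equation}
where $C$ and $\kappa$ depend only on $\delta$.

\subsection{Random lines and random segments}

As in \cite{BT}, the invariant measure $\mu$ on lines in $\HH^2$ is normalised so that the lines meeting a segment of length $t$ have measure $2t/\pi$. Those which meet it at an angle in $[\theta,\pi-\theta]$ have measure $2t\cos\theta/\pi$. The lines meeting a compact convex polygon $P$ have measure $\per(P)/\pi$, where $\per$ is the perimeter. For $s<1$, the zero cell of a Poisson line process with intensity measure $\frac{\pi s}2\mu$ is unbounded with positive probability \cite{BJST,PB}.

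A \emph{uniform segment} $S$ of length $\tau$ is the path in $X$ traced by $va_t$, $0\le t\le\tau$, where $v$ has law $m$. For $\Sigma$ as above, let $N$ be the number of lifts of $\Sigma$ met by a fixed lift of $S$. If $\Sigma$ is an arc or a union of closed geodesics, let $N_\theta\le N$ count those lifts which are met at an angle in $[\theta,\pi-\theta]$. In terms of the position $x$ on $\Sigma$, the angle $\varphi$ and the flow time $t$, the measure $m$ is $(2\pi V)^{-1}|\sin\varphi|\,dx\,d\varphi\,dt$. This gives Crofton's formula on $X$,
\begin{equation}\label{eq:crofton}
\EE N_\theta=\frac{2\cos\theta}{\pi}\,\frac{\tau\,\ell(\Sigma)}V,\qquad0\le\theta<\frac\pi2.
\end{equation}
To turn this expectation into a hitting probability, we need the second moment.

\begin{lemma}\label{lem:second}
Assume $\lambda_1(X)\ge\delta$ and $\tau\ge1$. Let $\Sigma$ be $r$-isolated, and let $U$ be its closed $1$-neighbourhood in $X$. Then, with constants depending only on $\delta$,
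\begin{align}
\EE N^2&\le\frac{C}{\min\{r,1\}^2}\,\frac{\tau|U|}V\Bigl(1+\frac{\tau|U|}V\Bigr),\label{eq:second1}\\
\EE N(N-1)&\le C\,\frac{\tau|U|}V\Bigl(e^{-\kappa r}+\frac{\tau|U|}V\Bigr)\qquad\text{if }r\ge1.\label{eq:second2}
\end{align}
\end{lemma}

\begin{proof}
Choose one visiting time for each of the $N$ lifts. These times differ by at least $r$, and after each of them the trajectory stays in $U$ for one unit of time. Hence
\[
\min\{r,1\}\,N\le\int_0^{\tau+1}\one_U(va_t)\,dt,
\]
and for $r\ge1$,
\[
N(N-1)\le\int_0^{\tau+1}\!\!\int_0^{\tau+1}\one_U(va_t)\one_U(va_{t'})\one_{\{|t-t'|\ge r-1\}}\,dt\,dt'.
\]
Square the first inequality, take expectations in both, and apply \eqref{eq:spherical} with time $|t-t'|$.
\end{proof}

If $\Sigma$ is an arc or a union of closed geodesics of total length $t$, then $|U|\le C(t+1)$. Moreover, $\one_{\{N_\theta\ge1\}}\ge N_\theta-N(N-1)$. For $r$-isolated $\Sigma$ with $r\ge1$ we therefore obtain
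\begin{equation}\label{eq:hit}
\PP(N_\theta\ge1)\ge\frac\tau V\Bigl[\frac{2\cos\theta}\pi\,t-C(t+1)\Bigl(e^{-\kappa r}+\frac{\tau(t+1)}V\Bigr)\Bigr].
\end{equation}

\subsection{Weil--Petersson random surfaces}

We use four known properties of the random surface $X_g$ in Theorem \ref{thm:wp}.
\begin{enumerate}[label=\textup{(W\arabic*)}]
\item\label{W1} There is $\delta>0$ such that $\PP(\lambda_1(X_g)\ge\delta)\to1$, see \cite{Mirzakhani}.
\item\label{W2} The lengths of the unoriented closed geodesics of $X_g$ converge in distribution, as a point process on $[0,\infty)$, to the Poisson process $\mathcal P$, see \cite{MP}.
\item\label{W3} There is $c>0$ such that, with probability tending to $1$, the closed geodesics of length less than $c\log g$ are simple and have pairwise disjoint embedded collars of width $c\log g$, see \cite{MT}.
\item\label{W4} For all measurable $F\ge0$, one has $\EE\sum_{\beta\in\mathcal S(X_g)}F(\ell(\beta))\le C\int_0^\infty F(t)\,te^t\,dt$.
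\end{enumerate}
Property \ref{W4} follows from Mirzakhani's integration formula and the following estimates for Weil--Petersson volumes from \cite[Section 3]{Mirzakhani}:
\[
V_{g,k}(t_1,\ldots,t_k)\le e^{(t_1+\cdots+t_k)/2}V_{g,k},\qquad V_{g-1,2}+\sum_{j=1}^{g-1}V_{j,1}V_{g-j,1}\le CV_{g,0}.
\]

\section{From closed geodesics to independent segments}\label{sec:coupling}

Let $(X_g)$ be an expander sequence and assume $\liminf L/V>0$. For the rest of the paper, put
\[
\tau\coloneqq\sqrt V,\qquad b\coloneqq(\log V)^2,\qquad\Delta\coloneqq5\log L,\qquad n\coloneqq\Bigl\lfloor\min\Bigl\{V,\frac{L-\Delta-1}{\tau+b}\Bigr\}\Bigr\rfloor .
\]
Then
\begin{equation}\label{eq:ntau}
n\tau\sim\min\{L,V^{3/2}\},\qquad\text{and}\qquad L-n\tau=O\bigl(\sqrt V(\log V)^3\bigr)\ \text{ if }L\le V\log V.
\end{equation}
In particular, \eqref{eq:scaling} implies $2n\tau/(\pi V)\to s$, also for $s=\infty$.

\begin{proposition}\label{prop:coupling}
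For large $g$ there are a random closed curve $\omega$ on $X$, containing geodesic segments $S_1,\ldots,S_n$, and a random closed geodesic $\gamma$, possibly non-primitive, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The law of $\gamma$ is within $o(1)$, in total variation, of the uniform law on the closed geodesics of length at most $L$.
\item The law of $(S_1,\ldots,S_n)$ is within $o(1)$, in total variation, of the law of $n$ independent uniform segments of length $\tau$.
\item The curves $\omega$ and $\gamma$ are freely homotopic, and corresponding lifts have Hausdorff distance at most $1/V$.
\item The remainder $\omega'$ of $\omega$ consists of $n$ paths of total length at most $L-n\tau+2$. It meets a given union $\Sigma$ of closed geodesics with probability at most $C\ell(\Sigma)(L-n\tau)/V+o(1)$.
\end{enumerate}
\end{proposition}

The proof uses an explicit closing lemma. Let $\mathcal U_\eps\subset G$ consist of the elements represented by a matrix whose entries differ from those of the identity by at most $\eps$.

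\begin{lemma}\label{lem:closing}
Let $\eps\le1/10$, $k_1,\ldots,k_q\in\mathcal U_\eps$ and $t_1,\ldots,t_q\ge2$. Then $W=a_{t_1}k_1\cdots a_{t_q}k_q$ is hyperbolic, the segment $[i,ie^{t_1}]$ lies within distance $O(\eps)$ of its axis, and
\[
\ell(W)=t_1+\cdots+t_q+O(q\eps),\qquad\frac{\partial\ell(W)}{\partial t_1}=1+O(\eps^2).
\]
The implied constants are absolute.
\end{lemma}

\begin{proof}
Consider the cone $\{(z_1,z_2):|z_2|\le\eps z_1\}$ in $\RR^2$. Each $k_j$ maps it into $\{|z_2|\le3\eps z_1\}$ and multiplies the first coordinate by a factor in $[1-2\eps,1+2\eps]$. The matrix $a_{t_j}$ multiplies the first coordinate by $e^{t_j/2}$ and the slope by $e^{-t_j}\le1/3$. Thus $W$ preserves the cone and has an eigenvector in it, with eigenvalue $\exp(\frac12\sum_jt_j+O(q\eps))>1$. This proves that $W$ is hyperbolic with the stated length. It also shows that the attracting fixed point satisfies $|\xi_+|\ge e^{t_1}/(3\eps)$. In the same way, each $k_j^{-1}a_{-t_j}$ maps the boundary interval $[-3\eps,3\eps]$ into itself, so the other fixed point satisfies $|\xi_-|\le3\eps$.

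In the next two formulas, the case $\xi_+=\infty$ is understood as a limit. For $1\le y\le e^{t_1}$, the distance $\rho$ from $iy$ to the axis is given by
\[
\sinh\rho=\frac{|y^2+\xi_+\xi_-|}{y\,|\xi_+-\xi_-|}=O(\eps).
\]
The entries $W_{11}$ and $W_{22}$ depend on $t_1$ through the factors $e^{t_1/2}$ and $e^{-t_1/2}$. Differentiating the identity $2\cosh(\ell(W)/2)=W_{11}+W_{22}$ therefore yields
\[
\frac{\partial\ell(W)}{\partial t_1}=\frac{W_{11}-W_{22}}{2\sinh(\ell(W)/2)}=\frac{\xi_++\xi_-}{\xi_+-\xi_-}=1+O(\eps^2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:coupling}]
We define a measure on closed chains of segments and evaluate it in two ways.

\emph{Step 1: Closed chains.} Put $\eps=V^{-4}$. Choose a smooth probability density $\psi$ on $G$, supported in $\mathcal U_\eps$, whose derivatives of order at most $3$ are $O(\eps^{-6})$. Define a kernel on $M$ by
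\[
\Psi(\Gamma x,\Gamma y)\coloneqq V\sum_{h\in\Gamma}\psi(x^{-1}hy).
\]
Its integral with respect to $m$ in either variable is $1$. Since $\sys(X)\ge\delta$, for large $g$ at most one term of the sum is non-zero. Hence $\|\Psi(u,\cdot)\|_*$ and $\|\Psi(\cdot,u)\|_*$ are $O(V^{25})$, and \eqref{eq:mixing} gives
\begin{equation}\label{eq:kernel}
\int_M\Psi(u,v)\Psi(va_t,u')\,m(dv)=1+O(V^{-2}),\qquad u,u'\in M,\ t\ge b.
\end{equation}

Let $t_j=\tau$ for $j=2,4,\ldots,2n$ and $t_j=b$ for $j=3,5,\ldots,2n-1$. The time $t_1$ ranges over the interval $I$ on which $T\coloneqq t_1+\cdots+t_{2n}$ belongs to $[L-\Delta-1,L+1]$. By the choice of $n$, we have $t_1\ge b$ on $I$. With $u_{2n+1}=u_1$, define a measure on $I\times M^{2n}$ by
\[
dQ\coloneqq\prod_{j=1}^{2n}\Psi(u_ja_{t_j},u_{j+1})\;dt_1\,m(du_1)\cdots m(du_{2n}).
\]
Almost everywhere with respect to $Q$, there are unique $k_j\in\mathcal U_\eps$ with $u_{j+1}=u_ja_{t_j}k_j$. The curve $\omega$ follows the geodesic with initial vector $u_j$ for time $t_j$, and then moves by a jump of length $O(\eps)$ to the base point of $u_{j+1}$. We let $S_i$ be the piece starting at $u_{2i}$.

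Put $W=a_{t_1}k_1\cdots a_{t_{2n}}k_{2n}$. If $u_1=\Gamma x$, then $xWx^{-1}\in\Gamma$ represents the free homotopy class of $\omega$. Let $\gamma$ be the oriented closed geodesic in this class. Lemma \ref{lem:closing}, applied to all cyclic permutations of the product, proves (c) and shows that
\begin{equation}\label{eq:length}
\ell(\gamma)=T+O(V^{-3}).
\end{equation}

\emph{Step 2: The mass of a closed geodesic.} Let $f$ be the density on $G$ of the image of $dt_1\prod_j\psi(k_j)\,dk_j$ under $W$. It is continuous, and its support is a compact set of hyperbolic elements. Integrating out $t_1,u_2,\ldots,u_{2n}$ and unfolding, we find that the conjugacy class $[h]$ of $h\in\Gamma\setminus\{1\}$ has mass
\[
Q([h])=\int_{\Gamma\backslash G}\sum_{h'\in[h]}f(x^{-1}h'x)\,dx=\ell_0(h)\,\mathcal O(\ell(h)),\qquad\mathcal O(t)\coloneqq\int_{\mathsf A\backslash G}f(x^{-1}a_tx)\,dx.
\]
Here $\mathsf A=\{a_t:t\in\RR\}$, and $\ell_0(h)$ is the length of the primitive geodesic underlying $h$. By Weyl's integration formula \cite[Chapter V]{Knapp}, the image of $f(x)\,dx$ under the translation length has the continuous density $c_1\sinh^2(t/2)\,\mathcal O(t)$, where $c_1>0$ is an absolute constant.

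On the other hand, fix $k_1,\ldots,k_{2n}$. By Lemma \ref{lem:closing}, the map $t_1\mapsto\ell(W)$ has derivative $1+O(\eps^2)$, and the image of $I$ contains $[L-\Delta,L]$. The density above is therefore $1+O(\eps^2)$ almost everywhere on this interval, and by continuity everywhere on it. Thus, with an absolute constant $c_2>0$ and uniformly in $h$,
\begin{equation}\label{eq:mass}
Q([h])=(c_2+o(1))\,\ell_0(h)\,e^{-\ell(h)}\qquad\text{if }L-\Delta\le\ell(h)\le L.
\end{equation}

\emph{Step 3: The law of the segments.} Put $w(t)=e^{t-L}\one_{[L-\Delta,L]}(t)$ and $dQ'=w(\ell(\gamma))\,dQ$. Our probability measure is the normalisation of $Q'$.

Integrate out the vectors with odd index by means of \eqref{eq:kernel}. Under $Q$, the density of $(t_1,u_2,u_4,\ldots,u_{2n})$ with respect to $dt_1\otimes m^{\otimes n}$ is then uniformly $(1+O(V^{-2}))^n=1+o(1)$. Since $\tau\ge b$, the same holds for $(t_1,u_1,u_3,\ldots,u_{2n-1})$. Together with \eqref{eq:length}, this gives
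\[
\int|w(\ell(\gamma))-w(T)|\,dQ\le2\int_\RR\sup_{|z|\le CV^{-3}}|w(t+z)-w(t)|\,dt=o(1).
\]
Also $\int_Iw(T)\,dt_1=1-e^{-\Delta}$. Hence $Q'$ has total mass $1+o(1)$, and both the even and the odd vectors have a joint law within $o(1)$ of $m^{\otimes n}$. This proves (b).

The length bound in (d) holds because $T\le L+1$ and the jumps have total length $O(n\eps)$. The odd pieces are contained in segments with the same initial vectors and with deterministic lengths adding up to $L+1-n\tau$. To these we apply \eqref{eq:crofton} with $\theta=0$. A jump can meet $\Sigma$ only if an endpoint of some $S_i$ is within distance $1$ of $\Sigma$, which has probability at most $Cn\ell(\Sigma)/V+o(1)$. Since $n\le L-n\tau$, this proves (d).

\emph{Step 4: The law of $\gamma$.} By \eqref{eq:mass} and $\Delta=o(L)$, every oriented primitive geodesic with length in $[L-\Delta,L]$ has $Q'$-mass $(c_2+o(1))Le^{-L}$. A non-primitive geodesic of length at most $L$ is an iterate of a primitive one of length at most $L/2$, and all iterates of the latter together have mass $O(Le^{-L})$. By \eqref{eq:crude}, the non-primitive geodesics thus have total mass $O(VLe^{-L/2})=o(1)$.

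It follows that $\gamma$ is asymptotically uniform on the oriented primitive geodesics with length in $[L-\Delta,L]$, and that their number is $(1+o(1))e^L/(c_2L)$. By \eqref{eq:crude}, the number of shorter ones is $O(Ve^LL^{-5})$, which is negligible in comparison. This proves (a).
\end{proof}

From now on we treat $\gamma$ as uniform and $S_1,\ldots,S_n$ as independent uniform segments. Every union bound below is carried out for independent segments, so the error $o(1)$ from (b) is incurred only once for each union.

We call an arc or a union of closed geodesics \emph{$\theta$-free} if no $S_i$ meets it at an angle in $[\theta,\pi-\theta]$. Let $\theta,t_0,\eta$ be as in Lemma \ref{lem:stable}. By (c) and the convexity of the distance to a line, the following holds for large $g$:
\begin{equation}\label{eq:free}
\parbox{0.86\textwidth}{If $\gamma$ does not cross a closed geodesic $\alpha$, then every arc of length at least $t_0$ with both endpoints within distance $\eta$ of the same lift of $\alpha$ is $\theta$-free. In particular, $\alpha$ is $\theta$-free.}
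\end{equation}

\section{The subcritical regime: Proof of Theorem \ref{thm:sub}}\label{sec:sub}

We first show that few points of a convex polygon can see far in many directions.

\begin{lemma}\label{lem:polygon}
There are absolute constants $\theta_0,R_0,C_0>0$ with the following property. Let $P\subset\HH^2$ be a compact convex polygon and $R\ge R_0$. Let $P_R$ be the set of $z\in P$ such that every sector of opening $\theta_0$ at $z$ contains a segment of length $R$ which starts at $z$ and lies in $P$. Then $|P_R|\le C_0\per(P)/R$.
\end{lemma}

\begin{proof}
For a half-open dyadic interval $J\subset\RR$ of length $|J|$, consider the box $J\times[|J|,2|J|)$. These boxes tile $\HH^2$ and have area $1/2$. Let $\mathcal J$ be the finite family of intervals whose box meets $P_R$. Choose $\theta_0$ so small that, from every point in the box of $J$, the middle third of each half of $J$ is seen under an angle of at least $\theta_0$. By scaling, $\theta_0$ does not depend on $J$.

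Let $J'$ be a half of a member of $\mathcal J$. Then $P$ contains a segment of length $R$ which starts in the box of that member and is aimed at a point $\xi$ in the middle third of $J'$. At distance $t$ from its start, the segment is within Euclidean distance $O(|J'|e^{-t})$ of $\xi$, and its direction is within $O(e^{-t})$ of the vertical. If $t$ exceeds an absolute constant, every line which meets it there at an angle in $[\pi/4,3\pi/4]$ thus has both endpoints in $J'$. For large $R_0$, the lines which meet $P$ and have both endpoints in $J'$ therefore have $\mu$-measure at least $R/4$.

Next, we claim that a dyadic interval $J$ containing $k\ge1$ members of $\mathcal J$ contains $k+1$ pairwise disjoint halves of members. We use induction on the length of $J$. Suppose that its two halves contain $k_1$ and $k_2$ members. If $J\notin\mathcal J$, apply the induction hypothesis to each half with $k_i\ge1$. If $J\in\mathcal J$, a half with $k_i=0$ can be used itself, and we obtain $k_1+k_2+2=k+1$ intervals. This proves the claim.

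Applying it to the maximal members of $\mathcal J$, we find at least $\#\mathcal J$ pairwise disjoint halves. The corresponding sets of lines are disjoint. Hence $\per(P)/\pi\ge\#\mathcal J\cdot R/4\ge|P_R|R/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sub}]
Fix $R\ge R_0$. Call $z\in X$ \emph{open} if every sector of opening $\theta_0$ at $z$ contains the initial direction of a geodesic segment of length $R$ which stays at distance more than $1/V$ from $S_1\cup\cdots\cup S_n$. Let $Z$ be the area of the set of open points. We claim that
\begin{equation}\label{eq:open}
\EE Z\ge(p_*-o(1))V,
\end{equation}
where $p_*>0$ depends on $s$ but not on $R$.

By assumption there are $r_g\to\infty$ such that the ball of radius $R+1$ around $z$ is $r_g$-isolated for all $z$ outside a set of area $o(V)$. Fix such a point and a lift $B$ of this ball, and recall that $n\tau/V\to\pi s/2$. By \eqref{eq:second2}, the expected number of pairs of distinct lifts of $S_i$ which meet $B$ is $o(1/n)$. The expected number of lifts with an endpoint in $B$ is $O(1/V)=o(1/n)$. The initial vectors of the lifts of $S_i$ have $1/V$ times the Haar measure as their intensity measure. Consequently, the lines $l$ whose chord $l\cap B$ is covered by a lift of $S_i$ have intensity measure
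\[
\frac{\tau-\ell(l\cap B)}V\,\mu(dl).
\]
Up to an error $o(1/n)$ in total variation, $S_i$ thus leaves in $B$ either nothing or a single chord with sub-probability law $\frac{\pi s}{2n}\mu$. By Poisson approximation of the binomial distribution, the joint trace of $S_1,\ldots,S_n$ in $B$ converges in total variation to that of a Poisson line process with intensity measure $\frac{\pi s}2\mu$. The convergence is uniform in $z$.

Since $s<1$, the cell of this process which contains the centre of $B$ is unbounded with some probability $p>0$. By convexity, it then contains a ray from the centre. Divide the directions into $k$ equal sectors of opening at most $\theta_0/2$. By isotropy, each sector contains such a ray with probability at least $p/k$. These events are decreasing, so by the Harris--FKG inequality \cite[Theorem 20.4]{LP} they all occur with probability at least $p_*\coloneqq(p/k)^k$. The centre is almost surely an interior point of the cell, so the rays lie in its interior. Their initial segments of length $R$ therefore have positive distance from all lines. As $1/V\to0$, this proves \eqref{eq:open}.

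Changing one segment changes $Z$ by $O(\tau)$, with a constant depending on $R$. The Efron--Stein inequality gives $\operatorname{Var}Z=O(n\tau^2)=o(V^2)$. By \eqref{eq:ntau} and Proposition \ref{prop:coupling}(d), the $(R+1)$-neighbourhood of $\omega'$ has area $o(V)$. Thus, with probability tending to $1$, the open points outside this neighbourhood have area at least $p_*V/2$. By Proposition \ref{prop:coupling}(c), the segments attached to these points avoid $\gamma$.

If $\gamma$ is filling, the components of its complement lift to the interiors of compact convex polygons with total perimeter $2\ell(\gamma)\le2L$. Lemma \ref{lem:polygon} then gives $p_*V/2\le2C_0L/R$. Since $L\le\pi V/2$ for large $g$, this is impossible if $R>2\pi C_0/p_*$.
\end{proof}

\section{The supercritical regime: Proof of Theorem \ref{thm:super}}\label{sec:super}

In this section, $(X_g)$ is an expander sequence satisfying \ref{H1} and \ref{H2}, and \eqref{eq:scaling} holds. Let $\Sigma_D$ be the union of the closed geodesics of length at most $D$. For fixed $D$ and large $g$, these geodesics are simple and pairwise disjoint by \ref{H1}, and their number is bounded by \ref{H2}.

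\subsection{Short geodesics}

\begin{lemma}\label{lem:short}
For every $s\in(0,\infty]$ and $D>0$,
\[
\PP\bigl(\gamma\text{ crosses every }\beta\in\mathcal S(X)\text{ with }\ell(\beta)\le D\bigr)=\prod_{\beta\in\mathcal S(X),\ \ell(\beta)\le D}\bigl(1-e^{-s\ell(\beta)}\bigr)+o(1).
\]
\end{lemma}

\begin{proof}
Let $\Sigma$ be a non-empty union of components of $\Sigma_D$. Its length $t$ is bounded and at least $\delta$. By inclusion--exclusion, it suffices to show that $\gamma$ crosses no component of $\Sigma$ with probability $e^{-st}+o(1)$.

If $\gamma$ crosses no component, then $\Sigma$ is $\theta$-free by \eqref{eq:free}. By \ref{H1}, we may apply \eqref{eq:hit} with $r\to\infty$. By independence, the probability that $\Sigma$ is $\theta$-free is at most
\[
\exp\Bigl(-\frac{2n\tau}{\pi V}\bigl(t\cos\theta-o(1)\bigr)\Bigr)=e^{-st\cos\theta}+o(1).
\]
Since $\theta>0$ is arbitrary, this gives the upper bound.

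For the lower bound we may assume $s<\infty$. By \eqref{eq:crofton}, all $S_i$ avoid $\Sigma$ with probability at least $(1-\frac{2\tau t}{\pi V})^n=e^{-st}+o(1)$. By Proposition \ref{prop:coupling}(d) and \eqref{eq:ntau}, the remainder $\omega'$ meets $\Sigma$ with probability $o(1)$. If $\omega$ avoids $\Sigma$, then the geodesic $\gamma$ homotopic to it crosses no component of $\Sigma$.
\end{proof}

\subsection{Long geodesics}

A long simple geodesic may run parallel to itself, and is then much easier to avoid than its length suggests. Instead of taking a union bound over such geodesics, we follow each of them only until it first returns close to itself.

\begin{lemma}\label{lem:loop}
Let $R\ge r>0$, and let $\sigma$ be a segment in $\HH^2$ with $d(z,hz)\ge R+r$ for all $z\in\sigma$ and $h\in\Gamma\setminus\{1\}$. If $\sigma$ is not $r$-isolated, then it contains an $r$-isolated segment $[x,y]$ of length at least $R$ such that $d(y,hx)\le r$ for some $h\in\Gamma$ representing a simple closed geodesic.
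\end{lemma}

\begin{proof}
Among all $x,y\in\sigma$ and $h\ne1$ with $d(y,hx)\le r$, choose a triple which minimises $d(x,y)$. Since $R+r\le d(x,hx)\le d(x,y)+r$, we have $d(x,y)\ge R$. Suppose that $d(y',h'x')<r$ for some $x',y'\in[x,y]$ and $h'\ne1$. Then $x'\ne y'$, and moving these points slightly towards each other contradicts minimality. Hence $[x,y]$ is $r$-isolated.

We show that $[x,y]\cup[y,hx]$ projects to a simple closed curve. By isolation, $[x,y]$ is embedded in $X$. An interior point of $[y,hx]$ has distance less than $r$ from both $[x,y]$ and $h[x,y]$. If it belonged to a translate $h'[x,y]$, isolation would force both $h'=1$ and $h'=h$, which is impossible. Finally, suppose that distinct points $z,z'$ occur in this order on $[y,hx]$ and that $z=h'z'$ for some $h'\in\Gamma$. Then
\[
d(y,h'hx)\le d(y,z)+d(z',hx)<r.
\]
Isolation gives $h'h=1$, and hence $d(x,y)<r\le R$, a contradiction.

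The curve is therefore simple. It represents $h\ne1$, so it is freely homotopic to a simple closed geodesic.
\end{proof}

\begin{lemma}\label{lem:long}
If $s>s_0$, then
\[
\lim_{D\to\infty}\limsup_{g\to\infty}\PP\bigl(\text{some }\alpha\in\mathcal S(X)\text{ with }\ell(\alpha)>D\text{ is not crossed by }\gamma\bigr)=0.
\]
\end{lemma}

\begin{proof}
Fix $s_1\in(s_0,s)$, and recall that $2n\tau/(\pi V)\to s$ and $\tau b/V\to0$. By \eqref{eq:hit} we can fix a small $\theta>0$ and a large $r\ge2$ such that, for large $g$, every $(r-1)$-isolated arc $\sigma$ with $1\le\ell(\sigma)\le b+1$ satisfies
\begin{equation}\label{eq:arcbound}
\PP(\sigma\text{ is $\theta$-free})\le e^{-s_1\ell(\sigma)}.
\end{equation}
Take $\eta$ from Lemma \ref{lem:stable} with $t_0=1$, and use the corresponding test arcs.

Now let $R\ge r$ and $D=R+r$. In this proof, only constants with a subscript $R$ depend on $R$. Let $\Theta\subset X$ be the image of the open set of all $z$ with $d(z,hz)<D$ for some $h\in\Gamma\setminus\{1\}$. By \eqref{eq:displacement} and $\sys(X)\ge\delta$, the set $\Theta$ lies within a distance $\rho_R$ of $\Sigma_D$. For a number $t_R\ge2$ to be chosen, consider the following three families of $(r-1)$-isolated test arcs $[x,y]$:
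\begin{itemize}
\item $\mathcal F_1$ consists of those with length in $[b-1,b+1]$;
\item $\mathcal F_2$ consists of those with length in $[R-1,b+1]$ for which $d(y,hx)\le r+1$ for some $h$ representing a simple closed geodesic;
\item $\mathcal F_3$ consists of those with length in $[t_R-1,t_R+1]$ which start within distance $\rho_R+1$ of $\Sigma_D$.
\end{itemize}

\emph{Step 1: The families are unlikely to contain a $\theta$-free arc.} By \eqref{eq:net} and \eqref{eq:arcbound}, the probability for $\mathcal F_1$ is at most $CVe^{-(s_1-1)b}=o(1)$. Since $\Sigma_D$ has bounded length, the arcs in $\mathcal F_3$ have a bounded number of starting points. The probability for $\mathcal F_3$ is thus at most $C_Re^{-(s_1-1)t_R}$, and we choose $t_R$ so that this is at most $1/R$.

Next, we count the arcs in $\mathcal F_2$ of length at most $j$, where $j\ge1$. Fix $\beta\in\mathcal S(X)$ of length $\ell$, and an element $h$ representing one of its two orientations. An arc $[x,y]$ associated with $h$ satisfies $\ell\le d(x,hx)\le j+r+1$. By \eqref{eq:displacement}, the region $\{z:d(z,hz)\le j+r+2\}$ in the cylinder $\langle h\rangle\backslash\HH^2$ has area at most
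\[
\frac{2\ell\sinh((j+r+2)/2)}{\sinh(\ell/2)}\le Cje^{(j-\ell)/2}\le Cje^{s_0(j-\ell)},
\]
where we used $\delta\le\ell\le j+r+1$. This region contains the disjoint balls of radius $\eta/2$ around the possible points $x$. So the same expression bounds their number modulo $\langle h\rangle$, up to a constant. Given $x$, there are at most $C$ choices for $y$. Summing over $\beta$ and using \ref{H2}, we find at most $Cje^{s_0j}$ arcs. By \eqref{eq:arcbound}, the probability for $\mathcal F_2$ is at most
\[
C\sum_{j\ge R-1}je^{-(s_1-s_0)j},
\]
which tends to $0$ as $R\to\infty$.

\emph{Step 2: Excluding long geodesics.} Suppose that none of the three families contains a $\theta$-free arc, and let $\alpha\in\mathcal S(X)$ not be crossed by $\gamma$. We show that $\ell(\alpha)\le D$ if $g$ is large.

Given an $r$-isolated segment of length at least $2$ in a lift of $\alpha$, move its endpoints by at most $\eta$ to points of $Y$. The result is an $(r-1)$-isolated test arc whose length differs by at most $1$, and it is $\theta$-free by \eqref{eq:free}. Since $\mathcal F_2$ has no $\theta$-free member, Lemma \ref{lem:loop} now shows that every arc along $\alpha$ which avoids $\Theta$ and has length at most $b$ is $r$-isolated. Here an arc is allowed to wind around $\alpha$ several times.

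If $\alpha$ avoids $\Theta$, an arc of length $b$ along $\alpha$ thus produces a $\theta$-free member of $\mathcal F_1$. If $\alpha$ meets $\Theta$ and has a point at distance more than $t_R$ from $\Theta$, it contains an arc of length $t_R\le b$ which starts on $\partial\Theta$ and avoids $\Theta$. This produces a $\theta$-free member of $\mathcal F_3$. Both cases are excluded, so all of $\alpha$ lies within distance $t_R+\rho_R$ of $\Sigma_D$.

By \ref{H1}, for large $g$ distinct lifts of $\Sigma_D$ have distance at least $2(t_R+\rho_R)+1$. A lift of $\alpha$ is connected, so it stays within bounded distance of a single one of these lines and therefore coincides with it. Hence $\ell(\alpha)\le D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:super}]
The geodesic $\gamma$ is filling precisely if it crosses every member of $\mathcal S(X)$. By \ref{H2}, the full product and the product over $\ell(\beta)\le D$ differ by at most
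\[
\sum_{\beta\in\mathcal S(X),\ \ell(\beta)>D}e^{-s\ell(\beta)}\le Ce^{-(s-s_0)D}.
\]
Now apply Lemmas \ref{lem:short} and \ref{lem:long}, letting first $g\to\infty$ and then $D\to\infty$.
\end{proof}

\section{Random and arithmetic surfaces: Proof of Theorem \ref{thm:wp} and the corollaries}\label{sec:models}

\subsection{Proof of Theorem \ref{thm:wp}}

By Frullani's integral, for $a>1$,
\begin{equation}\label{eq:frullani}
\int_0^\infty e^{-at}\,\frac{\cosh t-1}t\,dt=\int_0^\infty\frac{e^{-(a-1)t}+e^{-(a+1)t}-2e^{-at}}{2t}\,dt=-\frac12\log\bigl(1-a^{-2}\bigr).
\end{equation}
For $a\le1$ the integral is infinite.

\begin{proof}[Proof of Theorem \ref{thm:wp}]
Fix $s_0>1$, with $s_0<s$ if $s>1$, and let $\eps>0$. By \ref{W1} and \ref{W2} there is $\delta>0$ such that $\lambda_1\ge\delta$ and $\sys\ge\delta$ hold with probability at least $1-\eps$ for large $g$. By \ref{W4} and Markov's inequality, the sum in \ref{H2} is bounded by a constant with probability at least $1-\eps$. Intersecting with the event in \ref{W3}, we obtain sets $\mathcal A_g$ of surfaces, of probability at least $1-3\eps$ for large $g$, such that every sequence $X_g\in\mathcal A_g$ is an expander sequence satisfying \ref{H1} and \ref{H2}. Since this applies to every such sequence, the errors in Theorem \ref{thm:super} and Lemma \ref{lem:short} tend to $0$ uniformly on $\mathcal A_g$. As $\eps$ is arbitrary, they tend to $0$ in probability.

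Let $\Pi_g(D)$ be the product in Lemma \ref{lem:short}. By \ref{W2} and \ref{W3}, it converges in distribution to
\[
\Pi(D)\coloneqq\prod_{t\in\mathcal P,\ t\le D}(1-e^{-st}),\qquad\text{where}\qquad\EE\Pi(D)=\exp\Bigl(-\int_0^De^{-st}\,\frac{\cosh t-1}t\,dt\Bigr)
\]
by the exponential formula for Poisson processes.

If $s\le1$, then $\EE\Pi(D)\to0$ as $D\to\infty$, so $\Pi(\infty)=0$ almost surely. Lemma \ref{lem:short} gives $\limsup_g\EE\Fill(X_g,L_g)\le\EE\Pi(D)$ for every $D$. This proves the theorem in this case.

If $s>1$, then \ref{W4} yields
\[
\EE|\Pi_g(D)-\Pi_g(\infty)|\le C\int_D^\infty te^{-(s-1)t}\,dt
\]
uniformly in $g$. Hence $\Pi_g(\infty)$ converges in distribution to $\Pi(\infty)$, and by Theorem \ref{thm:super} so does $\Fill(X_g,L_g)$. All these variables take values in $[0,1]$, so their expectations converge. Finally, $\EE\Pi(\infty)=\sqrt{1-s^{-2}}$ by \eqref{eq:frullani}.
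\end{proof}

\subsection{Proofs of Corollaries \ref{cor:moments} and \ref{cor:arith}}

\begin{proof}[Proof of Corollary \ref{cor:moments}]
By Theorem \ref{thm:wp} and the exponential formula, the limit equals
\[
\exp\Bigl(-\int_0^\infty\bigl(1-(1-e^{-st})^k\bigr)\frac{\cosh t-1}t\,dt\Bigr).
\]
Expand $1-(1-e^{-st})^k=\sum_{j=1}^k(-1)^{j+1}\binom kje^{-jst}$ and apply \eqref{eq:frullani} with $a=js$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:arith}]
These surfaces satisfy $\lambda_1\ge3/16$ by Selberg's theorem and the Jacquet--Langlands correspondence. For an element of $\Gamma(p)$, the norm equation gives $x_0^2\equiv1$ and hence $x_0\equiv1$ modulo $p^2$. Since the form has no non-trivial rational zero, $x_0=1$ holds only for the identity. All other elements have $|x_0|\ge p^2-1$ and trace $2x_0$, so the systole tends to infinity, as observed in \cite{BS}. Thus Theorem \ref{thm:sub} applies for $s<1$, and \ref{H1} holds trivially.

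To verify \ref{H2}, we use the counting argument of Sarnak and Xue \cite{SX}. Consider the non-identity elements of $\Gamma(p)$ with all $|x_j|\le T$. If any exist, then $T\ge p^2-1$, and there are $O(T/p^2)$ choices for $x_0$ and $O(T/p)$ choices for $x_3$. By the divisor bound, the equation $Ax_1^2+Bx_2^2=x_0^2-1+ABx_3^2$ then has $O_\eps(T^\eps)$ solutions. In total there are $O_\eps(T^{2+\eps}/p^3)$ elements.

The group $\Gamma(p)$ is normal and of index $O(p^3)$ in a fixed cocompact lattice. Within this lattice, an element of translation length at most $t$ is conjugate to one whose axis meets a fixed compact set, and which therefore has $|x_j|\le Ce^{t/2}$. Each conjugacy class splits into $O(p^3)$ classes of $\Gamma(p)$. The surface thus has $O_\eps(e^{(1+\eps)t})$ closed geodesics of length at most $t$, uniformly in $p$. Hence \ref{H2} holds for every $s_0>1$. For $s>1$, the product in Theorem \ref{thm:super} tends to $1$ because the systole tends to infinity.
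\end{proof}

\begin{remark}
On random surfaces, the critical case $s=1$ is decided by the divergence of \eqref{eq:frullani}, which involves only geodesics of bounded length. Congruence surfaces have no such geodesics in the limit, and our results leave the case $s=1$ open for them.
\end{remark}

\section{Arbitrary expanders: Proof of Theorem \ref{thm:exp}}\label{sec:exp}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Write $\varsigma=\sys(X)$. By \eqref{eq:crude}, the assumption on $L$ implies $\liminf L/V>0$, so Proposition \ref{prop:coupling} applies. Take $\eta$ from Lemma \ref{lem:stable} with $\theta=\pi/4$ and $t_0=\delta/8$. If $\gamma$ is not filling, it fails to cross some $\alpha\in\mathcal S(X)$. Approximate a segment of length $\varsigma/4$ in a lift of $\alpha$ by a test arc. Since $\eta\le\delta/16$, this arc has length in $[\varsigma/8,\varsigma/2]$, and it is $\theta$-free by \eqref{eq:free}.

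By \eqref{eq:net} and \eqref{eq:crude}, there are at most $CVe^{\varsigma/2}\le CV^2$ test arcs with length in this range. Each of them is $(\varsigma/2)$-isolated, since $d(z,hz')\ge d(z,hz)-d(z,z')$. Its $1$-neighbourhood has area at most $C\varsigma$, and $\tau\varsigma/V\to0$. By \eqref{eq:crofton} and \eqref{eq:second1}, a single uniform segment satisfies
\[
\PP(N_\theta\ge1)\ge\frac{(\EE N_\theta)^2}{\EE N^2}\ge c\,\frac{\tau\varsigma}V.
\]
Using \eqref{eq:ntau}, we conclude that
\[
1-\Fill(X,L)\le CV^2\exp\Bigl(-\frac{c\,\varsigma\min\{L,V^{3/2}\}}V\Bigr)+o(1).
\]
This tends to $0$ if $C_\delta$ is large enough.

For the second assertion, glue $2g-2$ pairs of pants with boundary lengths $1$ according to a sequence of cubic expander graphs. The resulting surfaces have $\lambda_1$ bounded from below, see \cite{BuserCubic}. By the collar lemma \cite[Chapter 4]{Buser}, their systoles are bounded from below as well, and the $3g-3$ gluing curves have pairwise distance at least $1$. A path of length $t$ therefore meets at most $t+1$ of these curves.

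Let $L=g\log g$, and let $Z$ be the number of gluing curves avoided by all $S_i$. By \eqref{eq:crofton}, for large $g$,
\[
\EE Z\ge(3g-3)\Bigl(1-\frac{2\tau}{\pi V}\Bigr)^n\ge(3g-3)e^{-L/V}\ge g^{9/10}.
\]
The Efron--Stein inequality gives $\operatorname{Var}Z\le n(\tau+1)^2=O(g^{3/2}\log g)$. Thus $Z\ge g^{9/10}/2$ with probability tending to $1$. By Proposition \ref{prop:coupling}(d) and \eqref{eq:ntau}, the remainder $\omega'$ meets only $O(\sqrt g(\log g)^3)$ gluing curves. With probability tending to $1$, the curve $\omega$ therefore avoids one of them, and $\gamma$ is not filling.
\end{proof}

\end{document}
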